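\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,geometry,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Subd}{\Sub_{\mathrm{d}}}
\newcommand{\IRS}{\operatorname{IRS}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Mg}{\ol{\mc{M}}{}^{\mathrm{IRS}}_g}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\title[The closure of the ergodic IRSs]{On the closure of the ergodic invariant random subgroups of $\PSL(2,\RR)$}
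\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closure of the set of ergodic invariant random subgroups of $\PSL(2,\RR)$. Apart from the whole group and the degenerations of lattices of bounded covolume, it consists of the discrete invariant random subgroups that have no cocompact components and whose density of cusps is at least twice their density of finite area components. In particular, the non-cocompact invariant random subgroups do not form a Poulsen simplex, contrary to a remark of Bowen. We prove that they do form one once a lower bound on the systole is imposed. We also show that the IRS compactifications of moduli space converge as the genus tends to infinity, and we identify their limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a second countable locally compact group and $\Sub(G)$ its compact space of closed subgroups. The conjugation invariant probability measures on $\Sub(G)$ are called \emph{invariant random subgroups} (IRSs). They form a Choquet simplex $\IRS(G)$ whose extreme points are the ergodic IRSs. For instance, a random conjugate of a lattice $\Gamma\le G$ defines an ergodic IRS $\mu_\Gamma$.

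A basic problem is to find out where the ergodic IRSs accumulate. If $G$ has property (T), they form a closed set \cite{GW}. In a center-free simple Lie group of higher rank their only accumulation point is the trivial subgroup \cite{7S}. At the opposite extreme, Bowen \cite{Bow} proved that the IRSs of infinite index in a non-abelian free group form the \emph{Poulsen simplex}, the unique non-trivial metrizable simplex with dense extreme points \cite{LOS}. There are analogous results for lamplighter groups \cite{BGK} and for the traces of surface groups \cite{GIV}.

From now on let $G\coloneqq\PSL(2,\RR)$. This group has a wealth of ergodic IRSs \cite{7S2}. Bowen states without proof in \cite[Remark 1]{Bow} that the closed convex hull $\IRS_{nc}(G)$ of the ergodic IRSs that are not supported on cocompact subgroups is again a Poulsen simplex. Limits of lattices of one topological type are well understood. Gelander \cite{Gel15} defined the IRS compactification of a moduli space of hyperbolic surfaces as its closure in $\IRS(G)$. Krifka \cite{Kri} showed that its points come from nodal surfaces, each component being weighted by its area. To our knowledge the full closure of the ergodic IRSs has not been determined. We do this here, and the answer is not the one predicted in \cite{Bow}.

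A discrete IRS $\mu$ may be viewed as a random hyperbolic orbifold $X$ with a base vector. We attach two numbers to it. The \emph{density of finite area components} $a(\mu)$ is the expectation of $1/\area(X)$. The \emph{density of cusps} $c(\mu)$ is the expected number of cusps per unit area; see Definition \ref{defn:densities}. We set
\[
\mc P\coloneqq\{\mu\in\IRS(G)\text{ discrete} : X \text{ is almost surely non-compact and } c(\mu)\ge 2a(\mu)\}.
\]
For a disjoint union $L=X_1\sqcup\dots\sqcup X_m$ of finite area orbifolds $X_i=\Gamma_i\backslash\HH^2$ we put
\[
\mu_L\coloneqq\sum_{i=1}^m\frac{\area(X_i)}{\area(L)}\cdot\mu_{\Gamma_i}.
\]
Let $\mc N$ be the set of those $\mu_L$ for which either $m=1$, or each $X_i$ has a cusp and $L$ has at least $2m-2$ cusps. Our main result is the following.

\begin{thm*}[\ref{thm:main}]
The closure of the set of ergodic IRSs of $G$ is $\{\delta_G\}\cup\mc N\cup\mc P$. The closure of the set of ergodic IRSs of infinite covolume is $\mc P$.
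\end{thm*}

Let us explain where the inequality comes from. A finite area surface can occur in a limit of large connected surfaces only if it is attached to the remainder by thin necks, and in the limit each neck turns into two cusps. A connected graph has at least as many edges as vertices, up to one. So there have to be two cusps for each component on average. The theorem says that this count is the only obstruction.

For example, $\tfrac12(\delta_{\{1\}}+\mu_{\PSL(2,\ZZ)})$ is not a limit of ergodic IRSs, and so $\IRS_{nc}(G)$ is not a Poulsen simplex. Discarding all lattices does not repair the statement, because $\mc P$ is not a simplex; see Example \ref{ex:square}. It can be repaired by excluding thin parts. We say that $\Gamma\le G$ has \emph{systole at least $r$} if each of its non-trivial elements moves each point of $\HH^2$ by at least $r$.

\begin{thm*}[\ref{thm:poulsen}]
For every $r>0$ the IRSs of $G$ that almost surely have infinite covolume and systole at least $r$ form the Poulsen simplex.
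\end{thm*}

Finally, we consider limits of closed surfaces. We call an IRS \emph{sofic} if it lies in the closed convex hull of the $\mu_\Gamma$, where $\Gamma$ ranges over the torsion-free lattices. Let $\Mg$ be the IRS compactification of the moduli space of closed surfaces of genus $g$.

\begin{thm*}[\ref{thm:genus}]
As $g\to\infty$, the sets $\Mg$ converge in the Hausdorff topology to the set of sofic elements of $\mc P$.
\end{thm*}

We do not decide which IRSs are sofic. That question, raised in \cite{7S2}, is a continuous version of the Aldous--Lyons problem \cite{AL}, which has a negative answer for graphs \cite{BCLV}. The first two theorems do not depend on it.

Several ingredients are adapted from earlier work. The count of necks is a variant of the fact that infinite unimodular graphs have expected degree at least two \cite{AL}. Our crosswise gluing of slits plays the role of the edge switching in \cite{Bow}, and a related gluing was used to control systoles in \cite{AM}. The model metrics on necks are Wolpert's grafted metrics \cite{Wol}. The description of $\mc N$ extends Krifka's description of the IRS compactification to orbifolds.

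\subsection*{Outline of the paper}
Section \ref{sect:subgroups} collects what we need about discrete subgroups and defines the two densities. In section \ref{sect:inequality} we prove that limits of ergodic IRSs satisfy the stated conditions. Section \ref{sect:surgery} introduces three surgeries on measured families of orbifolds, and in section \ref{sect:closure} we use them to prove the theorems. That the surgeries change an IRS only slightly follows in each case from Lemma \ref{lem:comparison}, whose proof is postponed to section \ref{sect:proof}.

\section{The Space of Discrete Subgroups}\label{sect:subgroups}

\subsection{Chabauty Topology}

We take the unit disc as our model of $\HH^2$, and we fix its center $o$ and a unit tangent vector at $o$. The space $\Sub(G)$ is compact and metrizable. A sequence $H_k$ converges to $H$ if and only if every element of $H$ is a limit of elements $h_k\in H_k$, and every accumulation point of such a sequence lies in $H$.

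Let $\Subd(G)$ be the subspace of discrete subgroups. A group $\Gamma\in\Subd(G)$ corresponds to the oriented hyperbolic orbifold $X_\Gamma=\Gamma\backslash\HH^2$ with a base vector, and conjugation moves the base vector. Recall that $\area(X_\Gamma)\ge\pi/21$.

If $\Gamma_k\to\Gamma$ in $\Subd(G)$, then the non-trivial elements of $\Gamma_k$ stay away from the identity. Indeed, otherwise their powers would accumulate at non-trivial elements of $\Gamma$ arbitrarily close to it. Hence
\[
\ell_\Gamma(x)\coloneqq\inf_{\gamma\in\Gamma\setminus\{1\}}d(x,\gamma x)\in[0,\infty]
\]
is continuous on $\Subd(G)\times\HH^2$. It descends to a function $\ell$ on $X=X_\Gamma$, and we call $X^\delta\coloneqq\{\ell>\delta\}$ the \emph{$\delta$-thick part}.

\begin{lemma}\label{lem:chabauty}
Let $\Gamma_k\to\Gamma$ in $\Subd(G)$. Write $X=X_\Gamma$ and $X_k=X_{\Gamma_k}$, and let $D\ni o$ be a closed, convex, locally finite fundamental polygon for $\Gamma$.
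\begin{enumerate}[(i)]
\item Every compact subset of the interior of $D$ embeds in $X_k$ for large $k$. In particular, the covolume is lower semicontinuous.
\item If $B_k\subseteq X_k$ is the ball of a fixed radius about the base point, then $\limsup\area(B_k)\le\area(X)$.
\item If $X$ is compact, then for large $k$ the $X_k$ are compact of bounded diameter, and $\area(X_k)\to\area(X)$.
\item Suppose that $\Gamma$ is a lattice and $\ell_\Gamma(o)>\delta>0$. Then the component $W_k$ of $X_k^\delta$ containing the base point satisfies $\limsup\area(W_k)\le\area(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) failed, a limit of non-trivial elements of $\Gamma_k$ would be a non-trivial element of $\Gamma$ identifying two interior points of $D$.

Let $K\subseteq D$ be compact and let $\Omega$ be a bounded open neighborhood of $K$, with area as close to that of $K$ as we like. A compact subset of $\Gamma K$ is covered by finitely many translates of $K$. It therefore lies in $\Gamma_k\Omega$ for large $k$. This proves (ii).

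For (iii) take $K=D$. Then $\ol\Omega\subseteq\Gamma_k\Omega$, so $\Gamma_k\Omega$ is open and closed and hence equals $\HH^2$.

For (iv) take $K=D\cap\{\ell_\Gamma\ge\delta/2\}$, which is compact. For large $k$,
\[
\ol\Omega\cap\{\ell_{\Gamma_k}>\delta\}\subseteq\ol\Omega\cap\{\ell_\Gamma\ge\delta/2\}\subseteq\Gamma_k\Omega .
\]
So the image of $\Omega$ meets $X_k^\delta$ in a set that is open and closed in $X_k^\delta$. This set contains $W_k$.
\end{proof}

\subsection{Thin Parts}

By the Margulis lemma we may fix $0<s<1/2$ such that the following holds for all $0<\delta\le s$ and all $X$; see \cite{Bea,Bus}. Each component of $\{\ell\le\delta\}$ is a disc about a cone point, a cusp region, a collar about a simple closed geodesic, or the quotient of a neighborhood of an axis by an infinite dihedral group. Only the collars have two sides. We call their core geodesics the \emph{$\delta$-necks} of $X$.

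Put $\kappa\coloneqq2\sinh(s/2)$. A cusp component of $\{\ell\le s\}$ is isometric to
\begin{equation}\label{eq:cusp}
(\RR/\kappa\ZZ)\times[1,\infty)\quad\text{with the metric}\quad y^{-2}(dx^2+dy^2),
\end{equation}
and it has area $\kappa$.

For a neck $\gamma$ of length $t<s$ let $N(\gamma)$ be the component of $\{\ell\le s\}$ containing it. At distance $w$ from $\gamma$ we have $\sinh(\ell/2)=\sinh(t/2)\cosh w$. Hence $N(\gamma)$ has area $2\alpha(t)$, where
\[
\alpha(t)\coloneqq\frac{t}{\sinh(t/2)}\sqrt{\sinh^2(s/2)-\sinh^2(t/2)} .
\]
The function $\alpha$ is decreasing, and $\alpha(t)\to\kappa$ as $t\to0$.

For $0\le\delta<s$ let $F_\delta\subseteq\Subd(G)$ be the set of groups containing a parabolic or hyperbolic element that has translation length at most $\delta$ and moves $o$ by at most $s$. These sets are closed in $\Subd(G)$, and they decrease to $F_0$ as $\delta\to0$. A group lies in $F_0$ exactly when its base point lies in one of the regions \eqref{eq:cusp}.

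\subsection{Invariant Random Subgroups}

We recall three standard facts.

First, $G$ is isolated in $\Sub(G)$, and almost every proper subgroup is discrete for any IRS; see \cite[Theorem 2.9]{7S} and \cite{Gel18}. So the discrete IRSs form a compact set, which contains every ergodic IRS other than $\delta_G$.

Second, an ergodic IRS of finite covolume equals $\mu_\Gamma$ for a lattice $\Gamma$ \cite{SZ}.

Third, every discrete IRS satisfies the \emph{mass transport principle} \cite{AB,BT}. That is,
\[
\int\!\!\int_X F(X,o,y)\,dy\,d\mu=\int\!\!\int_X F(X,y,o)\,dy\,d\mu
\]
for every non-negative Borel function $F$ on the isometry classes of doubly pointed oriented orbifolds. In particular, the base point almost surely avoids any isometry invariant subset of area zero.

\begin{defn}\label{defn:densities}
For a discrete IRS $\mu$ we set
\[
a(\mu)\coloneqq\int\frac{d\mu(\Gamma)}{\area(X_\Gamma)},\qquad c(\mu)\coloneqq\frac{\mu(F_0)}{\kappa},\qquad e(\mu)\coloneqq c(\mu)-2a(\mu),
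\]
where $1/\infty=0$.
\end{defn}

If $L$ is a disjoint union of $m$ finite area orbifolds with $n$ cusps in total, then $a(\mu_L)=m/\area(L)$ and $c(\mu_L)=n/\area(L)$. By Lemma \ref{lem:chabauty}(i) the function $a$ is upper semicontinuous.

\section{The Cusp Inequality}\label{sect:inequality}

\subsection{Counting Necks}

Let $0<\delta<s$. If the base point of $X_\Gamma$ lies in a component $W$ of the $\delta$-thick part, we put $\theta_\delta(\Gamma)\coloneqq1/\area(W)$. Otherwise we put $\theta_\delta(\Gamma)\coloneqq0$.

\begin{lemma}\label{lem:count}
Every discrete IRS $\mu$ satisfies
\[
\int\theta_\delta\,d\mu\le a(\mu)+\frac{\mu(F_\delta)}{2\alpha(\delta)} .
\]
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the components of $X^\delta$ and whose edges are the $\delta$-necks. It is connected, because all other thin components have only one side. The sets $N(\gamma)$ are pairwise disjoint and have area at least $2\alpha(\delta)$, and a base point in one of them gives a group in $F_\delta$. We may treat the cases of finite and infinite area separately.

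Suppose that $X$ has finite area almost surely. By mass transport, the integral of a function equals the integral of its average over all base points of $X$. If the graph has $V$ vertices and $E$ edges, then the average of $\theta_\delta$ is $V/\area(X)$. The average of the indicator function of $F_\delta$ is at least $2\alpha(\delta)E/\area(X)$. The claim follows from $V\le1+E$.

Suppose now that $X$ has infinite area almost surely. Then so has $X^\delta$. Indeed, otherwise every point could spread a unit mass uniformly over $X^\delta$, and the points of $X^\delta$ would receive infinite mass.

Fix $0<\eta<1$. Declare every vertex of infinite area to be a root, and every other vertex to be a root independently with probability $\eta$. There is a root with probability one. Each vertex $W$ that is not a root now selects an edge $\gamma$ leading to a vertex strictly closer to the set of roots. It does so with probability proportional to $\area(W\cap N(\gamma))$. No edge is selected twice. So the probability $q(W,\gamma)$ that $W$ selects $\gamma$ satisfies
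\[
\sum_W q(W,\gamma)\le1,\qquad \sum_\gamma q(W,\gamma)=1-\eta\quad\text{if }\area(W)<\infty .
\]
Define
\[
F(X,x,y)\coloneqq\frac{q(W,\gamma)}{\area(W)\area(N(\gamma))}\qquad\text{for }x\in W,\ y\in N(\gamma),
\]
and $F\coloneqq0$ otherwise. The base point sends mass $(1-\eta)\theta_\delta$. It receives mass only on $F_\delta$, and there at most $1/(2\alpha(\delta))$. We conclude by applying mass transport and letting $\eta\to0$.
\end{proof}

\begin{prop}\label{prop:inequality}
Let $\mu_k\to\mu$ be a convergent sequence of discrete IRSs. Then
\[
2a(\mu)\le c(\mu)+2\liminf_{k\to\infty}a(\mu_k).
\]
If $a(\mu_k)\to0$, then $\mu\in\mc P$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:chabauty}(iv) the lower semicontinuous envelope of $\theta_\delta$ is at least $1/\area(X_\Gamma)$ whenever $\ell_\Gamma(o)>\delta$. Since $F_\delta$ is closed, Lemma \ref{lem:count} and the portmanteau theorem give
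\[
\int_{\{\ell_\Gamma(o)>\delta\}}\frac{d\mu(\Gamma)}{\area(X_\Gamma)}\le\liminf_{k\to\infty}a(\mu_k)+\frac{\mu(F_\delta)}{2\alpha(\delta)} .
\]
Letting $\delta\to0$ proves the inequality.

By Lemma \ref{lem:chabauty}(iii) the cocompact lattices of covolume less than $A$ form an open set. Its $\mu_k$-measure is at most $A\cdot a(\mu_k)$. So it is $\mu$-null for every $A$ if $a(\mu_k)\to0$.
\end{proof}

\subsection{Lattices of Bounded Covolume}

For surfaces without cone points the next proposition follows from \cite{Kri}.

\begin{prop}\label{prop:bounded}
Let $\Gamma_k$ be lattices of bounded covolume with $\mu_{\Gamma_k}\to\mu$. Then $\mu\in\mc N$.
\end{prop}

\begin{proof}
We may assume that the areas of $X_k=X_{\Gamma_k}$ converge to some $A$. Passing to subsequences, choose points $x_k^1,\dots,x_k^m\in X_k$ at which $\ell$ is bounded away from zero and whose mutual distances tend to infinity. We may assume that the conjugates of $\Gamma_k$ based at $x_k^i$ converge to a discrete group $\Gamma^i$. Let $A_i$ be its covolume. By Lemma \ref{lem:chabauty}(i), compact parts of the interiors of fundamental polygons of the $\Gamma^i$ embed disjointly in $X_k$. Hence the $\Gamma^i$ are lattices, and
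\begin{equation}\label{eq:lower}
A\cdot\mu\ge\sum_{i=1}^m A_i\cdot\mu_{\Gamma^i}.
\end{equation}

In particular $m\le21A/\pi$, so we may take $m$ to be maximal. Then for every $\delta>0$ the set $X_k^\delta$ stays within bounded distance of the points $x_k^i$. By Lemma \ref{lem:chabauty}(ii) we get $A\cdot\mu\{\ell_\Gamma(o)>\delta\}\le\sum_iA_i$. Letting $\delta\to0$ gives $A\le\sum_iA_i$, so \eqref{eq:lower} is an equality. Thus $\mu=\mu_L$ for $L=\bigsqcup_iX_{\Gamma^i}$, and $\area(L)=A$.

If some $\Gamma^i$ is cocompact, then $m=1$ by Lemma \ref{lem:chabauty}(iii). Otherwise every component of $L$ has a cusp. If $n$ is the total number of cusps, Proposition \ref{prop:inequality} gives $2m/A\le n/A+2/A$.
\end{proof}

\section{Surgery on Measured Families}\label{sect:surgery}

\subsection{Measured Families}

We use the language of Borel foliations with an invariant transverse measure \cite{Con,MS}.

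\begin{defn}
A \emph{family} is a standard Borel space $L$ that is partitioned into connected hyperbolic Riemann orbifolds, called \emph{leaves}, with the following properties.
\begin{enumerate}[(i)]
\item The relation of lying on the same leaf and the orders of the cone points are Borel.
\item The complement of the cone points is covered by countably many \emph{boxes}. A box is a Borel embedding of $\HH^2\times Z$, with $Z$ standard Borel, such that each \emph{plaque} $\HH^2\times\{z\}$ is a holomorphic chart on a leaf. Each leaf contains countably many plaques.
\item There is a $\sigma$-finite measure $\nu$ on the \emph{transversals}, i.e.\ the Borel sets meeting each leaf in a countable set. It is invariant under Borel bijections that preserve leaves.
\item The total mass $\area(L)$ obtained by integrating the hyperbolic area of the plaques against $\nu$ is finite and positive.
\end{enumerate}
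A family is \emph{ergodic} if every Borel union of leaves is null or conull.
\end{defn}

The Poincar\'e metric $\rho$ of the leaves is Borel, since it is the decreasing limit of the Poincar\'e metrics of an exhaustion by relatively compact domains. A point of $L$ chosen according to area, together with a uniformly chosen direction, determines a random discrete subgroup. We denote its law by $\mu_L$. A finite union of finite area orbifolds with the counting measure is a family, and then $\mu_L$ is the measure from the introduction.

\begin{lemma}\label{lem:dictionary}
For every family $L$ the measure $\mu_L$ is an IRS, and it is ergodic if $L$ is. Every ergodic discrete IRS equals $\mu_L$ for an ergodic family $L$.
\end{lemma}

\begin{proof}
The group $G$ acts on the leafwise unit tangent bundle of $L$, and $\mu_L$ is the distribution of the stabilizers. Over a box the measure is the product of a Haar measure and $\nu$. As $G$ is unimodular, such a measure is $G$-invariant if and only if $\nu$ is invariant; see \cite{Con,MS}. This proves the first claim.

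Conversely, every IRS is the stabilizer distribution of a probability measure preserving action on a standard Borel space \cite[Theorem 2.6]{7S}. If the IRS is ergodic, we may pass to an ergodic component of the action. Let $L$ be the quotient by the compact stabilizer of $o$. The lacunary Borel sections of \cite{Kec} provide the boxes, and the same correspondence provides $\nu$.
\end{proof}

In each cusp of each leaf we choose, in a Borel way, a point on the boundary of the region \eqref{eq:cusp}. This identifies the set of cusps with a transversal $C(L)$, and
\[
\nu(C(L))=c(\mu_L)\cdot\area(L).
\]

We shall use the following forms of the Schwarz lemma, applied on universal covers \cite{Ahl,Yau}. If a conformal metric $g$ has curvature at most $-(1-\eta)<0$ away from isolated zeros, then $\rho\ge(1-\eta)g$. If $g$ is smooth and complete, with curvature at least $-(1+\eta)$, then $\rho\le(1+\eta)g$.

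The next lemma will be proved in section \ref{sect:proof}.

\begin{lemma}\label{lem:comparison}
Let $L_k$ and $L_k'$ be families with $\area(L_k)=1$. Let $U_k\subseteq L_k$ be a Borel set that is open in the leaves. Suppose that $U_k$ is identified with a subset of $L_k'$, compatibly with the orbifold structures and the transverse measures. Write $\rho'=u_k\rho$ on $U_k$, where $\rho$ and $\rho'$ are the Poincar\'e metrics of $L_k$ and $L_k'$. Assume that
\begin{enumerate}[(a)]
\item for every $R>0$ the area of $\{x\in L_k: B(x,R)\not\subseteq U_k\}$ tends to zero,
\item for every $\eta>0$ the $\rho$-area of $\{u_k<1-\eta\}$ tends to zero, and
\item $\limsup\area(L_k')\le1$.
\end{enumerate}
Then $\area(L_k')\to1$ and $\mu_{L_k'}-\mu_{L_k}\to0$ in the weak* topology.
\end{lemma}

\subsection{Plumbing and Pinching}

On a cylinder the metric $h(y)^{-2}(dx^2+dy^2)$ has curvature $hh''-(h')^2$. The curvature is $-1$ for $h(y)=y$ and for
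\[
\sigma_T(y)\coloneqq\frac{2T}{\pi}\sin\Big(\frac{\pi y}{2T}\Big).
\]
We have $2y/\pi\le\sigma_T(y)\le y$ on $[1,T]$, and $\sigma_T(y)-y=O(T^{-2})$ in $C^2([1,3])$. Fix a smooth function $\chi$ with values in $[0,1]$ that vanishes for $y\le2$ and equals $1$ for $y\ge3$.

Let $L$ be a family, and let $\tau$ be a $\nu$-preserving Borel involution without fixed points on a Borel subset of $C(L)$. Let $T\ge4$. In each of these cusps remove the part $y>T$. Then glue the boundary circles of cusps paired by $\tau$ via $(x,T)\sim(-x,T)$. We call the result $L^T$ a \emph{plumbing} of $L$. The measure $\nu$ is invariant for the enlarged leaves, because it is invariant for the old leaves and under $\tau$.

\begin{lemma}\label{lem:plumbing}
The plumbing $L^T$ is a family, and $\mu_{L^T}\to\mu_L$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Normalize $\area(L)=1$. In the truncated cusps replace $h(y)=y$ by $(1-\chi)y+\chi\sigma_T$. Since $\sigma_T$ is symmetric about $y=T$, this defines a smooth complete conformal metric $g_T$ on the leaves of $L^T$. Its curvature is $-1+O(T^{-2})$ uniformly. So the leaves are hyperbolic, and $\rho'=(1+O(T^{-2}))g_T$.

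Let $U_T\subseteq L$ be the complement of the parts $y\ge T$ of the paired cusps. On $U_T$ we have $\rho\le g_T\le(\pi^2/4)\rho$, and $g_T\to\rho$ pointwise. This gives (b) in Lemma \ref{lem:comparison}, and (c) follows by dominated convergence. Any given ball lies in $U_T$ for large $T$, which gives (a).
\end{proof}

We need the reverse operation only for finite unions of surfaces. To \emph{pinch} a simple closed geodesic means to cut along it and to attach a conformal half-infinite cylinder to each side.

\begin{lemma}\label{lem:pinching}
Let $L_k$ be finite unions of finite area hyperbolic surfaces, and let $\delta_k\to0$. Obtain $L_k'$ by pinching all primitive closed geodesics of length less than $\delta_k$. Then $\area(L_k')=\area(L_k)$ and $\mu_{L_k'}-\mu_{L_k}\to0$.
\end{lemma}

\begin{proof}
For large $k$ these geodesics are simple and disjoint, so there are at most $\area(L_k)$ of them. The areas agree by Gauss--Bonnet, which gives (c). Let $U_k$ be the complement of the geodesics. The $R$-neighborhood of a geodesic of length $t$ has area at most $2t\sinh R$, which gives (a).

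By the collar lemma \cite{Bus}, each side of a geodesic of length $t$ carries a cylinder $(\RR/\kappa\ZZ)\times[1,T]$ with $h=\sigma_T$ and $T=\pi\kappa/(2t)$. These cylinders have disjoint interiors. On the extended cylinder $y\ge1$ use $h=(1-\chi)\sigma_T+\chi y$. The resulting metric on $L_k'$ has curvature $-1+o(1)$. Moreover, $\sigma_T(y)/y\to1$ uniformly for $y\le\sqrt T$. By the Schwarz lemma $u_k\ge1-o(1)$ outside the parts $y>\sqrt T$. Each of these has area $O(T^{-1/2})$, which gives (b).
\end{proof}

\subsection{Gluing Along Slits}

Fix $r>0$. Let $L$ be a family and $S\subseteq L$ a transversal. Assume that the open discs of radius $r/2$ about the points of $S$ are embedded, pairwise disjoint and free of cone points. In each disc choose, in a Borel way, a geodesic segment of length $r/2$ whose midpoint is the center. We call it a \emph{slit}.

Given a $\nu$-preserving Borel involution of $S$ without fixed points, we cut along the slits and glue paired slits crosswise. Thus each pair of discs is replaced by a copy of one fixed annulus $Y$, the double cover of the disc branched at the endpoints of the slit. The two slits become a circle of length $r$, which we call a \emph{seam}. We denote the result by $L'$. Its leaves inherit a conformal metric $g$ of curvature $-1$, with two points of angle $4\pi$ on each seam. In particular they are hyperbolic, and $\rho'\ge g$.

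\begin{lemma}\label{lem:slits}
The space $L'$ is a family, and every cusp of $L$ is a cusp of $L'$. If $L_k'$ is obtained in this way from $(L_k,S_k)$ with $r$ fixed, $\area(L_k)=1$ and $\nu(S_k)\to0$, then $\area(L_k')\to1$ and $\mu_{L_k'}-\mu_{L_k}\to0$.
\end{lemma}

\begin{proof}
We have $\ell\ge r/2$ on the slits, so every cusp has a neighborhood that is not affected.

Let $U_k$ be the complement of the slits. The $R$-neighborhood of the slits has area at most $\nu(S_k)$ times the area of a ball of radius $R+r/4$. This gives (a), and (b) holds because $u_k\ge1$.

Let $Y_0\subseteq Y$ be the preimage of the closed disc of radius $3r/8$. Since $Y_0$ is compact, it has finite area in the Poincar\'e metric of $Y$. That metric dominates $\rho'$, so the copies of $Y_0$ contribute $O(\nu(S_k))$ to $\area(L_k')$.

Any other point $x$ has distance $d\ge r/8$ from the slits. The ball of radius $d$ in $\HH^2$ then maps holomorphically to a leaf of $L_k'$, with its center going to $x$. Hence
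\[
u_k(x)\le\coth^2(d/2)\le\coth^2(r/16).
\]
So the area of $L_k'$ is finite, and (c) follows from (a).
\end{proof}

\begin{lemma}\label{lem:systole}
Suppose that all leaves of $L$ have systole at least $r$, and that paired slits lie in different leaves. Then all leaves of $L'$ have systole at least $r$.
\end{lemma}

\begin{proof}
Since $\rho'\ge g$, it suffices to bound the $g$-length of essential loops. The metric $g$ is complete and locally CAT$(-1)$. Loops below a uniform length are contractible, because they lie in a small disc missing the seams or in a copy of $Y_0$. So every non-trivial deck transformation has positive translation length, and therefore an axis; see \cite{BH}. It remains to exclude a closed $g$-geodesic $\beta$ of length less than $r$.

If $\beta$ misses the seams, it is a closed geodesic in a leaf of $L$. If it lies in a seam, it runs around that seam. In both cases it has length at least $r$.

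Otherwise, consider a component $\beta_0$ of the complement of the seams in $\beta$. It is a geodesic segment in a leaf $X$ of $L$ with both ends on slits. Slits are convex, so a lift of $\beta_0$ to $\HH^2$ joins two \emph{distinct} lifts of slits. These are at distance at least $r/2$. Hence $\beta_0$ is the only component, and the rest of $\beta$ lies in one seam.

Only one of the two slits forming this seam lies in $X$, so both ends of $\beta_0$ lie on that slit. Folding the seam onto the slit turns $\beta$ into a loop in $X$ of the same length. This loop is essential, because its lift joins distinct lifts of the slit. This contradicts our assumption on $X$.
\end{proof}

\section{Limits of Ergodic Invariant Random Subgroups}\label{sect:closure}

\subsection{The Closure of the Ergodic IRSs}

We first join finitely many IRSs of infinite covolume.

\begin{lemma}\label{lem:linking}
Let $\lambda=\sum_{j=1}^mp_j\lambda_j$ be a convex combination of ergodic IRSs of infinite covolume. Then there are ergodic families $L_k'$ with leaves of infinite area such that
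\[
\mu_{L_k'}\to\lambda\qquad\text{and}\qquad\liminf_{k\to\infty}c(\mu_{L_k'})\ge c(\lambda).
\]
If all $\lambda_j$ have systole at least $r$, the same can be arranged for the leaves of $L_k'$.
\end{lemma}

\begin{proof}
We may assume that all $p_j$ are positive. Write $\lambda_j=\mu_{L_j}$ with $L_j$ ergodic of area $p_j$. If no $r$ is given, choose $r>0$ such that $\{\ell\ge r\}$ has positive area in each $L_j$.

By Fubini's theorem some box of $L_j$ contains a transversal of positive measure that meets each plaque at most once and on which $\ell\ge r$. After shrinking it, we may assume that these plaques contain the balls of a fixed radius about its points. Then the graph joining points at leafwise distance less than $r$ is locally finite. It therefore has a Borel coloring with countably many colors \cite{KST}. Let $S_j$ be a color class of positive measure. The discs of radius $r/2$ about its points are embedded and disjoint. Moreover, $\nu$ has no atoms on $S_j$, since the leaves have infinite area and $L_j$ has finite area.

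For large $k$ choose disjoint subsets $S_j^+,S_j^-\subseteq S_j$ of measure $1/k$. After discarding a null union of leaves, there are measure preserving Borel bijections $S_j^+\to S_{j+1}^-$ for $j<m$. Let $L_k'$ be obtained from $\bigsqcup_jL_j$ by gluing slits along these bijections.

A Borel union of leaves of $L_k'$ is null or conull in each $L_j$. The gluings force the same alternative for all $j$, so $L_k'$ is ergodic. Its leaves have infinite area because $\rho'\ge g$. The remaining claims follow from Lemmas \ref{lem:slits} and \ref{lem:systole}.
\end{proof}

We also need an elementary fact about graphs. Let $n_1,\dots,n_m\ge1$ be integers with $m\ge2$ and $\sum_i n_i\ge2m-2$. We can choose $1\le d_i\le n_i$ with sum $2m-2$, and such numbers are the degrees of a tree. Therefore:
\begin{equation}\label{eq:tree}
\parbox{0.82\linewidth}{If $m$ orbifolds have at least one cusp each and at least $2m-2$ cusps in total, then some pairing of cusps has connected plumbings.}
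\end{equation}

\begin{thm}\label{thm:main}
The closure of the set of ergodic IRSs of $G$ is $\{\delta_G\}\cup\mc N\cup\mc P$. The closure of the set of ergodic IRSs of infinite covolume is $\mc P$.
\end{thm}

\begin{proof}
Let $\mu$ be a limit of ergodic discrete IRSs. Along a subsequence their covolumes are either bounded or tend to infinity, where the value $\infty$ is allowed. In the first case $\mu\in\mc N$ by Proposition \ref{prop:bounded}. In the second case $\mu\in\mc P$ by Proposition \ref{prop:inequality}.

Conversely, every element of $\mc N$ is a limit of lattices by \eqref{eq:tree} and Lemma \ref{lem:plumbing}. It remains to approximate a given $\mu\in\mc P$ by ergodic IRSs of infinite covolume. We do this in three steps.

\emph{Step 1: Reduction to finitely many components.} Let $\Lambda=\langle u,v\rangle$ be the group of the thrice-punctured sphere, with $u$ and $v$ parabolic. Let $\Gamma_0$ be the kernel of the homomorphism $\Lambda\to\ZZ$ given by $u\mapsto0$ and $v\mapsto1$. Conjugating $\Gamma_0$ by a random element of $\Lambda\backslash G$ gives an ergodic IRS $\lambda_0$ of infinite covolume with $e(\lambda_0)=c(\lambda_0)=1/(2\pi)$.

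Sample $\lambda_1,\lambda_2,\dots$ independently from the ergodic decomposition of $\mu$. Almost surely none of them is cocompact. By the law of large numbers, the averages $\bar\lambda_N=\frac1N\sum_{j=1}^N\lambda_j$ almost surely satisfy $\bar\lambda_N\to\mu$ and $e(\bar\lambda_N)\to e(\mu)\ge0$. We may thus replace $\mu$ by $t\lambda_0+(1-t)\bar\lambda_N$, with $t>0$ small and $N$ large. Now $\mu$ is a finite convex combination of ergodic IRSs with $e(\mu)>0$, and its part of infinite covolume has cusps.

\emph{Step 2: Reduction to one component of infinite covolume.} Apply Lemma \ref{lem:linking} to the part of $\mu$ of infinite covolume. The strict inequalities persist, so we may assume that $\mu=\mu_L$ with
\[
L=L_0\sqcup\bigsqcup_{j=1}^m X_j\times[0,w_j].
\]
Here $L_0$ is ergodic, has leaves of infinite area, and satisfies $c_0\coloneqq\nu(C(L_0))>0$. Each $X_j$ is a finite area orbifold with $n_j\ge1$ cusps, and the intervals carry Lebesgue measure. The inequality $e(\mu)>0$ becomes
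\begin{equation}\label{eq:budget}
c_0+\sum_{j=1}^m(n_j-2)w_j>0 .
\end{equation}

\emph{Step 3: Attaching the leaves of finite area.} We build an involution on a subset of $C(L)$ in finitely many rounds. At the start, the leaves of $L_0$ are \emph{attached} and all their cusps are \emph{free}.

In each round we take an unattached batch $X_j\times I$, where $I$ is an interval whose length is at most the measure of the free cusps. We pair the first cusp of each of its leaves with a free cusp, in a measure preserving way. This is possible modulo null sets because $\nu$ has no atoms. The batch is now attached, its other cusps become free, and the measure of the free cusps changes by $(n_j-2)|I|$.

We first attach the leaves with $n_j\ge2$. Meanwhile the measure of the free cusps never drops below $c_0$, so finitely many rounds suffice. By \eqref{eq:budget}, the measure of the free cusps then exceeds $\sum_{n_j=1}w_j$. So we can attach all leaves with one cusp as well.

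Let $L^T$ be the plumbing along this involution. After discarding a null union of leaves, each leaf of $L^T$ contains a truncated leaf of $L_0$. Hence the leaves of $L^T$ have infinite area. A Borel union of leaves that is null in $L_0$ is null in $L^T$, so $L^T$ is ergodic. Finally, $\mu_{L^T}\to\mu$ by Lemma \ref{lem:plumbing}.
\end{proof}

\begin{cor}
The set $\IRS_{nc}(G)$ is not a Poulsen simplex.
\end{cor}

\begin{proof}
The measure $\mu=\frac12(\delta_{\{1\}}+\mu_{\PSL(2,\ZZ)})$ lies in $\IRS_{nc}(G)$. It is not in $\mc N$, since it charges a group of infinite covolume. It is not in $\mc P$, since $c(\mu)=a(\mu)>0$. So it is not a limit of ergodic IRSs. By Milman's theorem every extreme point of $\IRS_{nc}(G)$ is such a limit. Hence the extreme points are not dense.
\end{proof}

Theorem \ref{thm:main} shows that the convex set $\mc P$ is closed. It is therefore the closed convex hull of the ergodic IRSs of infinite covolume. The following example shows that it is not a simplex.

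\begin{example}\label{ex:square}
Let $\mu_1\neq\mu_2$ be the IRSs of two once-punctured tori, and let $\mu_1'\ne\mu_2'$ be those of two four-punctured spheres. Then $e(\mu_i)=-1/(2\pi)$ and $e(\mu_j')=1/(2\pi)$. So $t\mu_i+(1-t)\mu_j'$ lies in $\mc P$ if and only if $t\le1/2$. It follows that the four measures $\mu_{ij}=\frac12(\mu_i+\mu_j')$ are extreme points of $\mc P$. However, $\mu_{11}+\mu_{22}=\mu_{12}+\mu_{21}$.
\end{example}

\subsection{Bounded Systole and the Poulsen Simplex}

\begin{thm}\label{thm:poulsen}
For every $r>0$ the IRSs of $G$ that almost surely have infinite covolume and systole at least $r$ form the Poulsen simplex.
\end{thm}

\begin{proof}
The groups of systole at least $r$ form a closed subset of $\Subd(G)$ that is also closed in $\Sub(G)$. They contain no parabolic elements, so such a group has infinite covolume if and only if it is not cocompact. By Lemma \ref{lem:chabauty}(iii) this is a closed condition as well.

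Thus we are considering the invariant probability measures on a compact metrizable $G$-space. They form a Choquet simplex. It has more than one point: it contains $\delta_{\{1\}}$, and the IRS of an infinite cyclic cover of any closed surface of systole at least $r$. By the Krein--Milman theorem the finite convex combinations of ergodic measures are dense in it. By Lemma \ref{lem:linking}, each such combination is a limit of ergodic measures in the same simplex.
\end{proof}

\subsection{Moduli Spaces of Large Genus}

\begin{thm}\label{thm:genus}
As $g\to\infty$, the sets $\Mg$ converge in the Hausdorff topology to the set $\mc Q$ of sofic elements of $\mc P$.
\end{thm}

\begin{proof}
A limit of closed surfaces whose genera tend to infinity is sofic, and it lies in $\mc P$ by Proposition \ref{prop:inequality}. Since $\IRS(G)$ is compact and metrizable, it remains to show that the distance from a given $\mu\in\mc Q$ to $\Mg$ tends to zero.

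Choose finite unions $L_k$ of finite area surfaces with $\mu_{L_k}\to\mu$. For small $\delta>0$ obtain $L_k^\delta$ by pinching the primitive closed geodesics of length less than $\delta$. We make two observations for fixed $\delta$.

First, let $O_\delta\subseteq\Subd(G)$ be the open set of groups containing an element $\gamma\neq1$ with $|\operatorname{tr}\gamma|<2\cosh(\delta/2)$ and $d(o,\gamma o)<s$. Each cusp of $L_k^\delta$ accounts for area at most $\kappa$ of the corresponding subset of $L_k$. Hence
\[
\liminf_{k\to\infty}c(\mu_{L_k^\delta})\ge\liminf_{k\to\infty}\frac{\mu_{L_k}(O_\delta)}{\kappa}\ge\frac{\mu(O_\delta)}{\kappa}\ge c(\mu).
\]

Second, the closed components of $L_k^\delta$ are the closed components of $L_k$ of systole at least $\delta$. Those of area at most $A$ lie in a compact set of cocompact lattices \cite{Mum}, and this set is $\mu$-null. The others number at most $\area(L_k)/A$. As $A$ is arbitrary, $L_k^\delta$ has $o(\area(L_k))$ closed components.

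Both observations remain true for $L_k'\coloneqq L_k^{\delta_k}$ if $\delta_k\to0$ slowly enough. By Lemma \ref{lem:pinching} we have $\mu_{L_k'}\to\mu$. Since $a$ is upper semicontinuous,
\[
\liminf_{k\to\infty}e(\mu_{L_k'})\ge e(\mu)\ge0 .
\]

Every finite area hyperbolic surface contains the interior of an ideal triangle, and thus an embedded disc of radius $1/2$. So we may glue a new thrice-punctured sphere to each closed component of $L_k'$ along a pair of slits with $r=1$. By Lemma \ref{lem:slits} this does not change the limit. Adding $o(\area(L_k))$ further thrice-punctured spheres as separate components makes $e$ non-negative, and does not change the limit either.

We may therefore assume that $\mu=\mu_L$, where $L$ is a finite union of surfaces with $n_i\ge1$ cusps and $\sum_i(n_i-2)\ge0$. Let $\area(L)=2\pi b$, and write $2g-2=Nb+j$ with $0\le j<b$. Let $L(g)$ consist of $N$ copies of $L$ and $j$ thrice-punctured spheres. Then $\mu_{L(g)}\to\mu$ as $g\to\infty$.

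The union $L(g)$ satisfies the hypothesis of \eqref{eq:tree}. Its Euler characteristic is $2-2g$, so it has an even number of cusps. Hence we can extend the pairing from \eqref{eq:tree} to all cusps. The plumbings are closed connected surfaces of genus $g$, and $\mu_{L(g)}\in\Mg$ by Lemma \ref{lem:plumbing}.
\end{proof}

In particular, for every continuous function $f$ on $\Sub(G)$, the supremum of $\int f\,d\mu_X$ over the closed surfaces $X$ of genus $g$ converges as $g\to\infty$.

\section{Proof of Lemma \ref{lem:comparison}}\label{sect:proof}

We begin with a statement about a single pair of orbifolds. Fix a metric on $\Sub(G)$.

\subsection{Conformal Embeddings of Large Balls}

\begin{lemma}\label{lem:local}
For every $\epsilon>0$ there is $R>1$ with the following property. Let $\Gamma$ and $\Gamma'$ be discrete groups, and suppose that the base point $x$ of $X_\Gamma$ is not a cone point. Let $\iota\colon B(x,R)\to X_{\Gamma'}$ be a holomorphic embedding of orbifolds that sends the base vector to a positive multiple of the base vector. If $\iota^*\rho'\ge(1-1/R)\rho$ at $x$, then $\Gamma$ and $\Gamma'$ have distance less than $\epsilon$.
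\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $R_k\to\infty$, and we may assume that $\Gamma_k\to H$ and $\Gamma_k'\to H'$ with $H\neq H'$. Lift $\iota_k$ to a holomorphic map $\varphi_k$ from the ball $B(o,R_k)\subseteq\HH^2$ to $\HH^2$, with
\[
\varphi_k(0)=0,\qquad\varphi_k'(0)\ge\sqrt{1-1/R_k}.
\]
By Montel's theorem and the Schwarz lemma, $\varphi_k$ converges to the identity uniformly on compact sets. So on any given ball an inverse $\varphi_k^{-1}$ is defined for large $k$, and it converges to the identity as well.

Since $\iota_k$ is injective, two points are $\Gamma_k$-equivalent if and only if their images under $\varphi_k$ are $\Gamma_k'$-equivalent. Let $\gamma_k\in\Gamma_k$ converge to $h\in H$. For large $k$ the map $\varphi_k\gamma_k\varphi_k^{-1}$ is defined on $B(o,1)$, and it sends each point into its own $\Gamma_k'$-orbit. The group $\Gamma_k'$ is countable, so by the identity theorem this map agrees with a single element $\gamma_k'\in\Gamma_k'$. Then $\gamma_k'\to h$, and so $H\subseteq H'$.

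The same argument with $\varphi_k^{-1}$ in place of $\varphi_k$ gives $H'\subseteq H$, a contradiction.
\end{proof}

\subsection{Comparing the Measures}

\begin{proof}[Proof of Lemma \ref{lem:comparison}]
Let $f$ be a continuous function on $\Sub(G)$ with $|f|\le1$, and let $0<\eta<1$. Choose $\epsilon>0$ such that $f$ varies by less than $\eta$ between groups at distance less than $\epsilon$. Let $R\ge1/\eta$ be as in Lemma \ref{lem:local}. Denote the area measures of $L_k$ and $L_k'$ by $m_k$ and $m_k'$, and set
\[
V_k\coloneqq\{x\in L_k: B(x,R)\subseteq U_k\text{ and }u_k(x)\ge1-1/R\}.
\]
By (a) and (b) we have $m_k(V_k)\to1$.

On $V_k$ we have $m_k'\ge(1-\eta)m_k$. Since $\eta$ is arbitrary, this and (c) give $\area(L_k')\to1$. It also follows that $m_k'-(1-\eta)m_k|_{V_k}$ is a positive measure of total mass $\eta+o(1)$.

The identification of $U_k$ with a subset of $L_k'$ is conformal, so it preserves the uniform measure on directions. By Lemma \ref{lem:local}, for almost every point of $V_k$ and every direction, the values of $f$ at the two associated groups differ by less than $\eta$. Therefore
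\[
\limsup_{k\to\infty}\left|\int f\,d\mu_{L_k'}-\int f\,d\mu_{L_k}\right|\le3\eta .
\]
Letting $\eta\to0$ finishes the proof.
\end{proof}

\end{document}
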